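\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\l{\lambda}
\def\w{\omega}
\def\e{\varepsilon}
\def\M{{\mathcal M}}
\def\U{{\mathcal U}}
\def\O{{\mathcal O}}
\def\G{{\mathcal G}}
\def\K{{\mathcal K}}
\def\ia{{\mathfrak a}}
\def\ic{{\mathfrak c}}
\def\im{{\mathfrak m}}
\def\o{\overline}
\def\Sym{\operatorname{Sym}}
\def\rk{\operatorname{rk}}
\def\WP{Weil-Petersson\ }

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\title[The canonical model in large genus]{The canonical model of the moduli space of curves in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\setcounter{section}{-1}

\begin{abstract}
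The canonical class of the moduli space of curves of large genus $g$ is
obtained as the polarization of a geometric invariant theory quotient,
using higher Gaussian maps. It is shown that pluricanonical forms on
$\o M_g$ embed $M_g$ away from a closed set of dimension
$$2g+O(1),$$
which is optimal up to the additive constant. The embedding extends to
singular curves: the canonical model of $\o M_g$ has an open subset which
is a moduli space of curves with arbitrary plane double and triple points,
including all $ADE$ singularities, subject to a linear bound on the
$\delta$-invariant and a positivity condition on the normalization.
\end{abstract}
\maketitle

\section{Introduction}
Grushevsky \cite{G} bounded the \WP volumes of moduli spaces of curves by
$C^g(2g)!$, as a step towards explicit intersection theory in large genus.
The asymptotics of these volumes are now known \cite{MZ,LX,W}. Bakker and
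Grushevsky \cite{BG} recently used volume estimates to show that the least
slope $s$ of an effective class $s\l-\delta$ on $\o\M_g$ has order
$(\ln g)^{-2}$. The canonical class has slope $13/2$, so in large genus
there is much room to spare in the theorem of Harris, Mumford and
Eisenbud \cite{HM,EH} that $\o M_g$ is of general type.

However, a volume estimate only counts sections, and does not say where
they vanish. It leaves open which curves the pluricanonical map embeds,
and what the points of its image, the canonical model, represent.
Describing this model is the goal of the Hassett-Keel program. The program
lowers the slope from $11$ to $13/2$, and is expected to bring in worse and
worse singular curves on the way. Its first steps, down to slope just below
$39/4$, are due to Hassett and Hyeon \cite{HH} and to Alper, Fedorchuk and
Smyth \cite{AFS3}. The later appearance of all $ADE$ singularities is
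predicted in \cite{AFS2}; see also \cite{CML}. The usual source of such
models, Hilbert points of canonical curves, only reaches slope $7+6/g$
\cite{AFS1}. Syzygy points have been proposed as a way to go further
\cite{DFS}, but their stability is hard to prove.

In this paper we replace the Hilbert point of a curve $X$ by the
restriction of forms on $X\times X$ to a thickened diagonal. The resulting
polarizations have slopes tending to $6$, and stability can be checked
directly. We prove that for large $g$ the canonical model contains all of
$M_g$ except a set of dimension at most $2g+O(1)$, while it misses the
trigonal locus, of dimension $2g+1$. We also prove that it contains a moduli
space of curves with plane double and triple points. The precise statement,
which allows plane singularities of any multiplicity at slopes closer to
$6$, is theorem \ref{result}. We describe an open subset of the model and
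not all of it; in particular, reducible curves are not treated.

The restriction maps we use are assembled from the Gaussian maps of Wahl
\cite{Wa}, and studying those by vanishing theorems on $X\times X$ goes
back to Wahl and to Bertram, Ein and Lazarsfeld \cite{BEL}. Our weight
estimate is modeled on Mumford's proof that linear stability implies Chow
stability \cite{Mu}. Invariants are turned into divisors as in Cornalba and
Harris \cite{CH}.

\section{Divisors and plane singularities}
We work over $\C$. The stack of stable curves is $\o\M_g$, and its coarse
space is $\o M_g$. Let $\l$ be the Hodge class, $\delta$ the total boundary,
and $\kappa=12\l-\delta$ the class of the \WP form divided by $2\pi^2$. For
rational $s>0$ put
$$R_s=\bigoplus_n H^0\big(\o\M_g,\,n(s\l-\delta)\big),\qquad
\o M_g[s]=\operatorname{Proj}R_s,$$
where $n\ge0$ runs over the integers with $ns\in\Z$. The Hassett-Keel model
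$\o M_g(\alpha)$ is $\o M_g[13/(2-\alpha)]$.

The canonical model is $\o M_g[13/2]$. Indeed, the canonical class of
$\o M_g$ is $13\l-2\delta-\delta_1$, and pluricanonical forms extend to a
resolution \cite{HM}. The term $\delta_1$ does not change the section ring,
because $\delta_1$ is swept out by pencils of elliptic tails on which
$13\l-2\delta-a\delta_1$ has degree $a-9$.

\begin{fact}[\cite{Mu}, 5.10]
\label{mumford}
For a family $f$ of stable curves, $\det Rf_*\w^n$ has class
$\l+\binom n2\kappa$.
\end{fact}

Let $\mathcal P$ be the stack of connected reduced projective curves of
arithmetic genus $g$, with plane singularities and ample dualizing sheaf
$\w$. Such curves are unobstructed, and their singularities can be deformed
independently. A general singular fiber in the versal deformation of a plane
curve singularity has one node. So $\mathcal P$ is smooth and irreducible,
and the stable curves with at most one node form an open substack whose
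complement has codimension at least two, both in $\mathcal P$ and in
$\o\M_g$. Hence on any open substack of $\mathcal P$ containing these
curves, line bundles and their sections are the same as on $\o\M_g$.

\section{The thickened diagonal}
Fix a rational $k>0$ and a large integer $N$ such that $n=kN$ is an integer.
For a curve $X$ in $\mathcal P$ let $I$ be the ideal of the diagonal in
$X\times X$, and put
$$V=H^0(\w),\qquad H=H^0(\w^N),\qquad
Q=H^0\big((\w^N\boxtimes\w^N)\otimes\O/I^n\big).$$
Multiplication and restriction give two maps
\begin{equation}
\label{maps}
\Sym^NV\otimes\Sym^NV\to Q,\qquad \Sym^NV\to H.
\end{equation}
Let $\U\subset\mathcal P$ be the locus where $\w^N$ and
$(\w^N\boxtimes\w^N)\otimes\O/I^n$ have no $H^1$.

\begin{prop}
\label{class}
The locus $\U$ is open and contains the stable curves with at most one node.
The spaces $Q$ form a vector bundle on it, of rank $n(4N+n-2)(g-1)$, with
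$$c_1(Q)=\sum_{j=0}^{n-1}\left(\l+\binom{2N+j}2\kappa-\binom{j+1}2\delta\right).$$
\end{prop}
\begin{proof}
If $X$ is locally $f(x,y)=0$, the completion of $X\times X$ along the
diagonal is $\O_X[[u,v]]/(f(x+u,y+v))$. The initial form $f_xu+f_yv$ is not
a zero divisor in $\O_X[u,v]$, since $X$ is reduced. Therefore
$I^j/I^{j+1}=\Sym^j\Omega_X$. The same description holds in families, and
shows that these sheaves are flat over the base. Our sheaf is thus flat,
with a filtration whose quotients are $\w^{2N}\otimes\Sym^j\Omega$,
$0\le j<n$. This gives openness and local freeness. The rank is computed on
a smooth curve.

On a stable curve with one node and for $j\ge1$, the sheaf $\Sym^j\Omega$
modulo torsion is the direct image of the $j$-th canonical power of the
normalization. All components of the normalization have positive genus, so
the quotients have no $H^1$.

It is enough to compute $c_1$ over nodal curves. On the universal curve
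$\Omega=\w\otimes J$, where $J=(x,y)$ is the ideal of the nodes, so
$\Sym^j\Omega=\w^j\otimes J^j$. The sheaf $\O/J^j$ has length
$\binom{j+1}2$ along the locus of nodes, which pushes forward to $\delta$.
Now apply fact \ref{mumford}.
\end{proof}

We will use the rational classes
$$L_Q=\frac{c_1(Q)}{2N\rk Q}-\frac\l g,\qquad
L_H=\frac{c_1(H)}{N\rk H}-\frac\l g.$$
As $N\to\infty$, we have
\begin{align*}
(g-1)L_Q&\to\frac{(k^2+6k+12)\kappa-k^2\delta}{12(k+4)}-\frac{g-1}g\l,\\
(g-1)L_H&\to\frac\kappa4-\frac{g-1}g\l.
\end{align*}
If we then let $g\to\infty$, these two classes tend to
\begin{equation}
\label{limits}
\frac{k^2+3k+6}{6(k+4)}\big(\sigma(k)\l-\delta\big)\quad{\rm and}\quad
\frac14(8\l-\delta),
\end{equation}
where
$$\sigma(k)=6+\frac{12(k+1)}{k^2+3k+6}.$$
For $k\ge1$ the function $\sigma$ decreases to $6$. So the thickened
diagonal gives small enough slopes, and what remains is to find the stable
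curves.

\section{The square of a curve}
Let $Y$ be a smooth curve of genus $h\ge2$. Denote by $K$ the canonical class
of $Y\times Y$ and by $\Delta$ the diagonal. Throughout, $C\ge4$ is a constant.

\begin{df}
The curve $Y$ is {\it $C$-positive} if $K-C\Delta$ is nef.
\end{df}

We first show that few curves fail this condition.

\begin{prop}
\label{gonality}
If $h\ge2C^2$, the Jacobian of $Y$ has endomorphism ring $\Z$, and $Y$ is not
$C$-positive, then $Y$ has gonality at most $10C^2$.
\end{prop}
\begin{proof}
Take an irreducible curve $\Gamma$ with $(K-C\Delta)\cdot\Gamma<0$. Let
$e_1,e_2$ be its degrees over the two factors, and put $e=e_1+e_2$. For some
integer $v$ the correspondence $\Gamma+v\Delta$ induces the zero
endomorphism, and so is linearly equivalent to a combination of fibers. It
follows that
$$K\cdot\Gamma=(2h-2)e,\qquad\Delta\cdot\Gamma=e+2hv,\qquad
\Gamma^2=2e_1e_2-2hv^2.$$
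By the choice of $\Gamma$ we have $he\le(2h-2-C)e<2hCv$, so $v>0$ and $e<2Cv$.
The curve $\Gamma$ dominates $Y$, so $\Gamma^2+K\cdot\Gamma\ge0$ by
adjunction. Thus
$$2hv^2\le\frac{e^2}2+2he\le hv^2+4hCv.$$
This gives $v\le4C$ and $e\le8C^2$. The effective divisors $\Gamma(y)+vy$,
$y\in Y$, are linearly equivalent and not all equal. Their degree is at most
$8C^2+4C$.
\end{proof}

\begin{fact}[\cite{CGT}]
\label{endo}
On an irreducible subvariety of $M_g$ of dimension at least $2g-1$, the
Jacobian of a very general curve has endomorphism ring $\Z$.
\end{fact}

Next we show that on a $C$-positive curve, linear series of small degree
have far smaller dimension than Clifford's theorem allows.

\begin{lm}
\label{series}
A linear series of dimension $r$ and degree $d$ on a $C$-positive curve satisfies
$$r\le d\cdot\max\left(\frac4C,\ \frac{2d}{h-1}\right).$$
\end{lm}
\begin{proof}
We may assume that $r\ge1$ and that there are no base points. Let $Y'$ be the
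normalization of the image, of genus $h'$. Let $Y\to Y'$ have degree $e$ and
ramification divisor $R$. Since $r\le d/e$, only the case $e<C/4$ needs proof.

The effective divisor $\Gamma=Y\times_{Y'}Y-\Delta$ has
$K\cdot\Gamma=2(e-1)(2h-2)$ and $\Delta\cdot\Gamma=\deg R$. So $\deg R<h-1$,
and by Riemann-Hurwitz $e(2h'-2)>h-1$. In particular $r\ge2$. Castelnuovo's
genus bound gives $h'\le(d/e)^2/(2r-2)\le(d/e)^2/r$, whence $r\le2d^2/(h-1)$.
\end{proof}

\section{Subspaces of canonical forms}
\begin{df}
Let $m\ge2$ be an integer. An integral projective curve $X$ of arithmetic
genus $g$ is {\it $(m,C)$-admissible} if its singularities are planar of
multiplicity at most $m$, and its normalization is a $C$-positive curve of
genus $h\ge(1-1/C)g$.
\end{df}

Fix $0<\e<1/64$. In this section and the next $X$ is $(m,C)$-admissible, and
\begin{equation}
\label{constants}
k\ge1,\qquad C\ge4k/\e,\qquad g\ge1/\e^2.
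\end{equation}
Let $\nu:Y\to X$ be the normalization and $L=\nu^*\w$. The conductor
$\ic=\nu_*\O_Y(-D)$ is given by a divisor of degree
$$\deg D=2(g-h)\le2g/C\le\e(2g-2).$$
Since $h-1\ge(g-1)/2$, lemma \ref{series} shows that for a divisor $E$ on $Y$
\begin{equation}
\label{few}
0\le\deg E\le\e(2g-2)\quad\Longrightarrow\quad h^0(E)\le1+8\e\deg E.
\end{equation}
Consequently every pencil on $Y$ has degree at least $1/(8\e)$. Thus $X$ is not
hyperelliptic, and $\w$ is very ample (\cite{Ha}, theorem 1.6). Canonical
curves of genus $g$ form a bounded family, so there is an integer $q\ge4$,
depending only on $g$, such that $V^j=H^0(\w^j)$ for all $j\ge q$. Here and
below a product of subspaces means the span of the products of sections.

A nonzero subspace $A\subset V\subset H^0(Y,L)$ has a base divisor on $Y$. We
need to compare its degree with the codimension of $A$.

\begin{lm}
\label{codim}
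If the base divisor $B$ of $A$ has degree $b$, then
$$g-\dim A\ge\left(\frac1m-8\e\right)b.$$
\end{lm}
\begin{proof}
Suppose that $b\ge2(g-h)$. Clifford's theorem and Riemann-Roch for $L-B$ give
$$g-\dim A\ge\min\big(b/2,\ b+1-(g-h)\big)=b/2.$$

Suppose that $b<2(g-h)$. Let $\ia\subset\O_X$ be the base ideal of $A$, and
$\ell=\sum\ell_p$ its colength. At each point $\ia_p\supset\im_p^{\ell_p}$,
so $b\le m\ell$. Serre duality and (\ref{few}) give
$$h^1(\ia\w)=\dim\operatorname{Hom}(\ia,\O_X)\le h^0(Y,B)\le1+8\e b.$$
Therefore $\dim A\le h^0(\ia\w)=g-1-\ell+h^1(\ia\w)\le g-b/m+8\e b$.
\end{proof}

\begin{lm}
\label{product}
If the nonzero subspaces $A_1,\ldots,A_p$ have base divisors
$B_1,\ldots,B_p$, then
$$A_1\cdots A_pV^q\supset H^0\big(Y,\ (p+q)L-B_1-\ldots-B_p-D\big).$$
\end{lm}
\begin{proof}
For $p=0$ this holds because $H^0(Y,qL-D)=H^0(\ic\,\w^q)$. Let $M$ be the line
bundle on the right for a given $p$. It has degree at least $(q-1)(2g-2)$,
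so $H^1(M-L+B_{p+1})=0$. If $\dim A_{p+1}\ge2$, two general elements of
$A_{p+1}$ generate $L-B_{p+1}$, and the base point free pencil trick gives
$$A_{p+1}H^0(M)=H^0(M+L-B_{p+1}).$$
If $\dim A_{p+1}=1$, then $L-B_{p+1}$ is trivial, and the equality is clear.
\end{proof}

\section{Ranks of the restriction map}
The main estimate says that a base point costs only $O(n)$ dimensions in $Q$.
Since $Q$ has dimension of order $n^2g$, for large $k$ this cost is small
even at a singular point.

\begin{prop}
\label{rank}
Let $G\ge D$ be a divisor on $Y$ such that $M=NL-G$ satisfies
\begin{equation}
\label{degree}
\deg M>n\deg D+(2h-2)\left(1+\frac nC\right).
\end{equation}
Then $X$ lies in $\U$, and the image of $H^0(M)\otimes H^0(M)$ in $Q$ has
codimension at most $2mn\deg G$.
\end{prop}
\begin{proof}
Put $\ia=\nu_*\O_Y(-G)$, which is an ideal of $\O_X$. We identify sheaves on
$Y\times Y$ with their direct images on $X\times X$. Then $\G=M\boxtimes M$ is
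the subsheaf of $\w^N\boxtimes\w^N$ defined by the ideal $\ia\boxtimes\ia$.
Let $\K$ be the kernel of the map from $\G$ to
$(\w^N\boxtimes\w^N)\otimes\O/I^n$.

Write $\ic_1,\ic_2$ for the conductors of the two factors. For local sections
$c$ of $\ic$ and $f$ of $\nu_*\O_Y$ we have
$$c(x)\big(f(x)-f(y)\big)=\big((cf)(x)-(cf)(y)\big)-f(y)\big(c(x)-c(y)\big).$$
Both $c$ and $cf$ lie in $\O_X$. So $I\O_{Y\times Y}$ contains
$\ic_1\O(-\Delta)$, and likewise $\ic_2\O(-\Delta)$. Hence
$$\K\ \supset\ I^n\G\ \supset\ \K':=(\ic_1^n+\ic_2^n)\,\G(-n\Delta).$$
The sheaves $\K$ and $\K'$ agree except at pairs of singular points, so
$\K/\K'$ has finite length. Consider the exact sequence
$$0\to\ic_1^n\ic_2^n\G(-n\Delta)\to
\ic_1^n\G(-n\Delta)\oplus\ic_2^n\G(-n\Delta)\to\K'\to0.$$
By (\ref{degree}), each of the three line bundles here is numerically the sum of
$K$, the nef class $\frac nC(K-C\Delta)$, and an ample class. Kodaira
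vanishing on $Y\times Y$ shows that $\K'$, and thus $\K$, has no higher
cohomology. Neither has $\G$. So $H^0(\G)$ maps onto $H^0(\G/\K)$, and
$H^1(\G/\K)=0$.

The quotient of $(\w^N\boxtimes\w^N)\otimes\O/I^n$ by $\G/\K$ is isomorphic to
the finite length sheaf
\begin{equation}
\label{coker}
\O/(I^n+\ia\boxtimes\ia).
\end{equation}
Hence $X\in\U$, and the cokernel of $H^0(M)\otimes H^0(M)\to Q$ is the space of
sections of (\ref{coker}).

To bound its dimension, let $\ell\le\deg G$ be the colength of $\ia$. The sheaf
$\O/(\ia\boxtimes\ia)$ has a filtration with $\ell$ quotients of the form
$\C_p\boxtimes\O_X$ and $\ell$ of the form $\ia\boxtimes\C_p$. On each of them
$I$ acts through $\im_p$. If $\mathcal F$ is torsion free of rank one on $X$,
and $t\in\im_p$ is general, then
$$\dim\mathcal F_p/\im_p^n\mathcal F_p\le\dim\mathcal F_p/t^n\mathcal F_p
=n\operatorname{mult}_pX\le mn.$$
Adding up, (\ref{coker}) has length at most $2\ell mn$.
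\end{proof}

In what follows, the meaning of ``$N$ is large'' and the implied constants
depend on $g,m,k,C$ and $\e$, but not on the curve or the subspace.

\begin{prop}
\label{fraction}
For large $N$ the curve $X$ lies in $\U$, and both maps (\ref{maps}) are
surjective. Let $A\subset V$ have a base divisor $B$ of degree $b$, and put
$d=2g-2-b$ and $W=A^{N-q}V^q$. Then
$$\frac{\dim W}{\dim H}\ge\frac d{2g-2}-O(1/N).$$
If $d>\e(2g-2)$, then also
$$\frac{\dim\operatorname{Im}(W\otimes W\to Q)}{\dim Q}\ge
1-\frac{2mb}{(k+4)(g-1)}-O(1/N).$$
\end{prop}
\begin{proof}
By lemma \ref{product}, $W$ contains $H^0(M)$ for $M=NL-G$ and
$G=(N-q)B+D$. As $\deg M=Nd+O(1)$, the first inequality follows. The right side
of (\ref{degree}) is at most $4kgN/C+O(1)$, and $4kg/C\le\e(2g-2)$. So if
$d>\e(2g-2)$ and $N$ is large, proposition \ref{rank} applies. It bounds the
codimension by $2mkbN^2+O(N)$, while $\dim Q=k(k+4)(g-1)N^2+O(N)$.

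The second map in (\ref{maps}) is surjective for $N\ge q$. For the first, apply
the proof of proposition \ref{rank} with $G=D$. It remains to see that
$H\otimes H$ maps onto the sections of $\O/(I^n+\ic_1\ic_2)$. From
$\ic_1\subset\ic_2+I$ we get $\ic_1^2\subset\ic_1\ic_2+I$, and so
$\ic_1^{2n}\subset\ic_1\ic_2+I^n$; similarly for $\ic_2$. Our sheaf is therefore
a quotient of $(\O_X/\ic^{2n})\boxtimes(\O_X/\ic^{2n})$. Finally $H$ maps onto
$\w^N/\ic^{2n}\w^N$, because $NL-2nD$ has degree at least $N(1-\e)(2g-2)>2h-2$.
\end{proof}

\section{Stability}
Put $s_m=\sigma(2m^2-4)$, so that
$$s_2=\frac{132}{17}=7.76\ldots,\qquad s_3=\frac{411}{61}=6.73\ldots$$
Fix $m\ge2$ and a rational $s$ with $6<s<s_m$. We now choose all the constants.

There is a unique $k_0>2m^2-4$ with $\sigma(k_0)=s$. For $k>k_0$ we have
$\sigma(k)<s<8$. So for a unique $\theta\in(0,1)$ the combination of the classes
(\ref{limits}) with coefficients $1-\theta$ and $\theta$ is a positive multiple
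of $s\l-\delta$. Put
$$\beta=(1-\theta)\frac{2m}{k+4}+\frac\theta2.$$
As $k$ decreases to $k_0$, we have $\theta\to0$ and $\beta\to2m/(k_0+4)<1/m$.
Fix a rational $k>k_0$ with $\beta<1/m$, and then an $\e>0$ with
\begin{equation}
\label{choice}
\theta>64\e,\qquad\beta+9\e<\frac1m.
\end{equation}
Let $C=4k/\e$. For large $g$, and then for large $N$, replace $\theta$ by the
nearby rational number for which $(1-\theta)L_Q+\theta L_H$ is exactly a positive
multiple of $s\l-\delta$. Then (\ref{constants}) holds, and (\ref{choice})
still holds with a margin independent of $N$.

When both maps (\ref{maps}) are surjective, a basis of $V$ turns them into a
point of a product of two Grassmannians, which we call the {\it Gaussian point}
of $X$. The group $SL_g$ acts on this product. We linearize the action by
$\O(p_1,p_2)$, where
$$2Np_1\rk Q:Np_2\rk H=(1-\theta):\theta.$$

\begin{thm}
\label{stable}
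For all large $g$, and all large $N$ with $kN\in\Z$, the Gaussian point of every
$(m,C)$-admissible curve of genus $g$ is stable.
\end{thm}
\begin{proof}
Give a basis $x_1,\ldots,x_g$ of $V$ weights $w_1\ge\ldots\ge w_g=0$, not all
zero. Let $w(Q)$ and $w(H)$ be the largest total weights of sets of monomials
mapping to bases of $Q$ and of $H$. By the Hilbert-Mumford criterion we must show
that
\begin{equation}
\label{HMcrit}
(1-\theta)\frac{w(Q)}{2N\dim Q}+\theta\frac{w(H)}{N\dim H}>
\frac1g\sum_{i=1}^gw_i=\sum_{i=1}^{g-1}(w_i-w_{i+1})\frac ig.
\end{equation}
Each of $w(Q)$ and $w(H)$ is the integral over $t>0$ of the dimension spanned by
the monomials of weight at least $t$.

Let $A_i=\langle x_1,\ldots,x_i\rangle$ have a base divisor of degree $b_i$, and
put $d_i=2g-2-b_i$. The space $A_i^{N-q}V^q$ is spanned by monomials of weight at
least $(N-q)w_i$. So proposition \ref{fraction} bounds the left side of
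(\ref{HMcrit}) from below by
\begin{equation}
\label{lower}
\sum_{i=1}^{g-1}(w_i-w_{i+1})\big((1-\theta)\rho_i+\theta\tau_i-O(1/N)\big),
\end{equation}
where $\tau_i=d_i/(2g-2)$, and
$$\rho_i=1-\frac{2mb_i}{(k+4)(g-1)}\ \ {\rm if}\ d_i>\e(2g-2),\qquad
\rho_i=0\ \ {\rm otherwise}.$$

The term $i=1$ needs improving, since $d_1=0$. Let $u=\lfloor(N-q)/2\rfloor$.
The space $x_1^uA_2^{N-q-u}V^q$ is spanned by monomials of weight at least
$(N-q)w_2+u(w_1-w_2)$. By lemma \ref{product} it has dimension at least
$Nd_2/2-O(1)$. So (\ref{lower}) remains a lower bound with $\tau_1=d_2/(8g-8)$.

For fixed $g$ the integers $i$ and $d_i$ take finitely many values. It is
therefore enough to check that $(1-\theta)\rho_i+\theta\tau_i>i/g$ for every $i$,
and then to take $N$ large. There are three cases.

If $i=1$, we use that every pencil on $Y$ has degree at least $1/(8\e)$. Then
$$\theta\tau_1>\frac{64\e}{8\e(8g-8)}>\frac1g.$$

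If $i\ge2$ and $d_i\le\e(2g-2)$, then (\ref{few}) gives
$i\le2(i-1)\le16\e d_i$. Hence
$$\frac ig\le\frac{32\e d_i}{2g-2}<\theta\tau_i.$$

If $d_i>\e(2g-2)$, then
$$(1-\theta)\rho_i+\theta\tau_i=1-\frac{\beta b_i}{g-1}.$$
For $b_i=0$ this exceeds $i/g$. For $b_i>0$ we note that
$\beta g/(g-1)\le\beta+\e$, and use (\ref{choice}) and lemma \ref{codim}:
$$\frac{\beta b_i}{g-1}\le\frac{(\beta+\e)b_i}g<
\left(\frac1m-8\e\right)\frac{b_i}g\le\frac{g-i}g.$$
\end{proof}

We can now prove the main result.

\begin{thm}
\label{result}
Let $m\ge2$, and let $s$ be rational with $6<s<s_m$. There are constants $C$ and
$g_0$, depending only on $m$ and $s$, such that the following holds for $g\ge g_0$.
\begin{enumerate}
\item There is an open substack of $\mathcal P$ which contains every
$(m,C)$-admissible curve and has a quasi-projective coarse moduli space $U$.
The sections in $R_s$ extend to it, and define an open immersion
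$U\to\o M_g[s]$.
\item The closed set $M_g\setminus U$ has dimension at most $2g+20C^2$.
\item If $s\le7$, then the stable base locus of $s\l-\delta$ meets $M_g$ in a set
of dimension at least $2g+1$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Take $N$ as in theorem \ref{stable}, and so large that the $N$-th Hilbert
point embeds the Hilbert scheme containing the canonical curves of genus $g$.
Consider the open substack of $\U$ formed by the integral curves for which $\w$
is very ample and the maps (\ref{maps}) are surjective. It equals $[T/PGL_g]$,
where $T$ is the locally closed subscheme of the Hilbert scheme parametrizing
their canonical models. The Gaussian point embeds $T$ in the product of
Grassmannians. Let $\o T$ be its closure, and $T^s$ the set of stable points of
$T$. Then $U=T^s/SL_g$ is a geometric quotient, open in $\o T/\!\!/SL_g$. It is the
coarse space of $[T^s/PGL_g]$, and contains the admissible curves by theorem
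\ref{stable}.

Let $F$ be an invariant polynomial of bidegree $(jp_1,jp_2)$ in the Pl\"ucker
coordinates. We can evaluate it on the maximal minors of the maps (\ref{maps}) at
every point of $\U$, whether or not they are surjective there. The result is a
regular section of a line bundle of class
$$2Njp_1\rk Q\cdot L_Q+Njp_2\rk H\cdot L_H,$$
which is a positive multiple of $s\l-\delta$. By section 1 and proposition
\ref{class}, sections on $\U$ and on $\o\M_g$ are the same. Thus for sufficiently
divisible $j$ we have $F\in R_s$, and all elements of $R_s$ are defined on $\U$.

A stable orbit is closed in the semistable locus. So for each point of $T^s$ there
is such an $F$ which is nonzero at that point and vanishes on $\o T\setminus T^s$.
The set $U_F=\{F\ne0\}$ is affine, and each function on it is an invariant divided
by a power of $F$. Hence $\O(U_F)\subset(R_s)_{(F)}$. The opposite inclusion holds
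because the elements of $R_s$ are regular on $\U$. So $U_F$ is identified with the
open set $\{F\ne0\}$ of $\operatorname{Proj}R_s$, and these identifications give the
open immersion.

(2) We may assume that $g_0\ge2C^2$. No curve in $M_g\setminus U$ is $C$-positive.
Take a component of this set of dimension at least $2g-1$. By fact \ref{endo} and
proposition \ref{gonality}, its very general curve has gonality at most $10C^2$.
Curves of gonality $d$ depend on at most $2g+2d-5$ moduli.

(3) A general trigonal curve moves in a pencil of stable curves on a rational
scroll, on which $\l$ has degree $g$ and $\delta$ has degree $7g+6$ (see
\cite{St}). So $s\l-\delta$ is negative on curves which sweep out the trigonal
locus. That locus has dimension $2g+1$.
\end{proof}

\section{Conclusion}
Since $13/2<s_3$, theorem \ref{result} applies to the canonical model with $m=3$.
For an absolute constant $C$ and all large $g$, the stable base locus ${\bf B}$ of
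the canonical class satisfies
$$2g+1\le\dim({\bf B}\cap M_g)\le2g+20C^2,$$
and pluricanonical forms embed $M_g$ away from a closed set obeying the same bounds.
Hwang and To \cite{HT} showed that a curve is $C$-positive once its hyperbolic
injectivity radius exceeds a number depending only on $C$. So the exceptional set
also lies in the part of $M_g$ where the systole is bounded by a constant
independent of the genus.

Admissible singular curves are easy to produce. A very general curve of large genus
is $C$-positive by proposition \ref{gonality}, and any collection of plane curve
singularities can be glued into it. Thus for large $g$ every collection of plane
double and triple points with total $\delta$-invariant at most $g/C$ occurs on a
curve which is a point of the canonical model, and nearby points of the model
represent the deformations of that curve. For a fixed rational $\alpha\ge0$ the same
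is true of the Hassett-Keel model $\o M_g(\alpha)$, with $C$ depending on $\alpha$,
for all $A_n$ singularities when $\alpha<43/132$, and for all plane triple points
when $\alpha<29/411$. An arbitrary plane curve singularity occurs in $\o M_g[s]$ once
$s>6$ is close enough to $6$ and $g$ is large. We do not claim that the thresholds
$s_m$ are sharp.

The lower limit $s>6$, however, cannot be removed from part (1) of the theorem. A
general pencil of plane curves of degree $d$ has $\l=g$ and $\delta=3(d-1)^2>6g$, so
all smooth plane curves lie in the stable base locus of $6\l-\delta$. A very general
one has endomorphism ring $\Z$ and gonality $d-1$, and so is $C$-positive when $d$ is
large.

\begin{thebibliography}{99}
\bibitem{AFS1} J.~Alper, M.~Fedorchuk, D.~Smyth, {\it Finite Hilbert stability of
(bi)canonical curves}, Invent. Math. {\bf 191} (2013).
\bibitem{AFS2} J.~Alper, M.~Fedorchuk, D.~Smyth, {\it Singularities with
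$\mathbb G_m$-action and the log minimal model program for $\o M_g$}, J. Reine Angew.
Math. {\bf 721} (2016).
\bibitem{AFS3} J.~Alper, M.~Fedorchuk, D.~Smyth, {\it Second flip in the Hassett-Keel
program: projectivity}, Int. Math. Res. Not. (2017).
\bibitem{BG} B.~Bakker, S.~Grushevsky, {\it The asymptotic slopes of $\o\M_g$ and
$\o{\mathcal A}_g$}, arXiv:2612.02343.
\bibitem{BEL} A.~Bertram, L.~Ein, R.~Lazarsfeld, {\it Surjectivity of Gaussian maps
for line bundles of large degree on curves}, Lecture Notes in Math. {\bf 1479} (1991).
\bibitem{CML} S.~Casalaina-Martin, R.~Laza, {\it Simultaneous semi-stable reduction
for curves with $ADE$ singularities}, Trans. Amer. Math. Soc. {\bf 365} (2013).
\bibitem{CGT} C.~Ciliberto, G.~van der Geer, M.~Teixidor i Bigas, {\it On the number of
parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic
Geom. {\bf 1} (1992).
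\bibitem{CH} M.~Cornalba, J.~Harris, {\it Divisor classes associated to families of
stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole
Norm. Sup. {\bf 21} (1988).
\bibitem{DFS} A.~Deopurkar, M.~Fedorchuk, D.~Swinarski, {\it Toward GIT stability of
syzygies of canonical curves}, Algebr. Geom. {\bf 3} (2016).
\bibitem{EH} D.~Eisenbud, J.~Harris, {\it The Kodaira dimension of the moduli space of
curves of genus $\ge23$}, Invent. Math. {\bf 90} (1987).
\bibitem{G} S.~Grushevsky, {\it An explicit upper bound for \WP volumes of the moduli
spaces of punctured Riemann surfaces}, Math. Ann. {\bf 321} (2001).
\bibitem{HM} J.~Harris, D.~Mumford, {\it On the Kodaira dimension of the moduli space
of curves}, Invent. Math. {\bf 67} (1982).
\bibitem{Ha} R.~Hartshorne, {\it Generalized divisors on Gorenstein curves and a theorem
of Noether}, J. Math. Kyoto Univ. {\bf 26} (1986).
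\bibitem{HH} B.~Hassett, D.~Hyeon, {\it Log minimal model program for the moduli space
of stable curves: the first flip}, Ann. of Math. {\bf 177} (2013).
\bibitem{HT} J.-M.~Hwang, W.-K.~To, {\it Injectivity radius and gonality of a compact
Riemann surface}, Amer. J. Math. {\bf 134} (2012).
\bibitem{LX} K.~Liu, H.~Xu, {\it Uniform asymptotics and the \WP constant},
arXiv:2610.33752.
\bibitem{MZ} M.~Mirzakhani, P.~Zograf, {\it Towards large genus asymptotics of
intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. {\bf 25} (2015).
\bibitem{Mu} D.~Mumford, {\it Stability of projective varieties}, Enseign. Math.
{\bf 23} (1977).
\bibitem{St} Z.~Stankova-Frenkel, {\it Moduli of trigonal curves}, J. Algebraic Geom.
{\bf 9} (2000).
\bibitem{Wa} J.~Wahl, {\it Gaussian maps on algebraic curves}, J. Differential Geom.
{\bf 32} (1990).
\bibitem{W} Q.~Wang et al., {\it Uniform large-genus asymptotics of \WP volumes and phase
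transitions of random hyperbolic surfaces}, arXiv:2610.35492.
\end{thebibliography}
\end{document}
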